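# Locality of the Braverman–Kazhdan–Ngô Schwartz space, and Poisson summation on the symmetric power monoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the locality conjecture for split reductive groups over non-archimedean fields: the $\rho$-Schwartz space is the space of compactly supported sections of a sheaf on the $L$-monoid. Its stalks are given by Schwartz spaces of Levi subgroups. The one hypothesis is the temperedness property needed to define the space, which is known for $GL_n$ and for all groups in characteristic $p>3$. As an application we prove a full Poisson summation formula, over all rational points of the monoid, for every symmetric power of $GL_2$ over a function field.

## 1. Introduction

### 1.1 Setting

Let $F$ be a non-archimedean local field with integers $\mathfrak o$, uniformizer $\varpi$ and residue cardinality $q$. Let $G$ be a split connected reductive group, with split maximal torus $T$ and Weyl group $W$. Put $\mathfrak a=X_*(T)\otimes\mathbb R$. In local statements we identify groups with their $F$-points. A function is *smooth* if it is bi-invariant under a compact open subgroup.

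Let $\rho:\hat G\to GL(V)$ be a representation, and assume that some character $\nu$ of $G$ is positive on all its weights. Put $\deg g=\operatorname{val}\nu(g)$. The weights span a cone $C\subset\mathfrak a$. The *$L$-monoid* $X_\rho$ is the normal affine monoid with unit group $G$ in which a cocharacter $\lambda$ has a limit at $0$ exactly when $\lambda\in C$.

We use the semisimple parameters $\varphi_\pi$ of Fargues and Scholze. By [FS, Theorem I.9.6] they are compatible with:

- **(P1)** parabolic induction;
- **(P2)** central characters and twisting by characters;
- **(P3)** products, and homomorphisms inducing an isomorphism of adjoint groups.

Any other parametrization with these properties would serve. To define $L$-factors one also needs:

- **(T)** For every unitary discrete series $\sigma$ of a Levi subgroup of $G$, the parameter $\varphi_\sigma$ is the semisimplification of a tempered $L$-parameter.

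Property (T) holds for $GL_n$ over every $F$, by the local Langlands correspondence. It holds for every $G$ if $\operatorname{char}F>3$, by [GHS, Theorem 1.2] and [LH].

Assume (T) and fix a nontrivial additive character $\psi$. Let $\Gamma$ be the unitary operator on $L^2(G)$ that multiplies $\pi(f)$ by $\gamma(\frac12,\pi,\rho,\psi)$. The *$\rho$-Fourier transform* is $\mathcal Ff=(\Gamma f)^\vee$, where $f^\vee(g)=f(g^{-1})$.

Following [G1, HY], in the unitary normalization, the *Schwartz space* $\mathcal S_\rho(G)$ consists of the functions $f$ in Harish-Chandra's space $\mathcal C(G)$ such that:

- $f$ has compact support on each coset of $G^1$, the common kernel of the unramified characters;
- for each discrete series $\sigma$ of a Levi subgroup, $\operatorname{Ind}(\sigma\xi)(f)/L(\frac12,\sigma\xi,\rho)$ is a Laurent polynomial in the unramified character $\xi$.

This space contains the basic function $b$, denoted $f_{\rho,1/2}$ in [Li].

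### 1.2 Previous work

Braverman and Kazhdan [BK], Sakellaridis [Sa] and Ngô [Ng] proposed that $X_\rho$ carries a theory like that of Godement and Jacquet on the space of matrices. Li [Li] studied $b$, leaving its relation to the monoid aside. Bouthier, Ngô and Sakellaridis [BNS] interpreted $b$ geometrically in equal characteristic.

Spectral constructions of the Fourier transform and of Schwartz spaces are due to L. Lafforgue [La2] and to Getz et al. [G1]. Hsu and Yao [HY] proved that $\mathcal S_\rho(G)$ is Fourier stable, that it produces the local $L$-factors, and that its elements have relatively compact support in $X_\rho(F)$.

Two problems concerning the monoid itself remained.

- **Locality.** Is $\mathcal S_\rho(G)$ stable under multiplication by locally constant functions on $X_\rho(F)$? This is stated as a conjecture in [HY, §1] and proved there for tori. It is classical in the Godement–Jacquet case.
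- **Boundary terms.** Poisson formulas for restricted test functions follow from functoriality [La2]. A formula for all test functions needs boundary terms. To my knowledge, terms attached to the rational points of the boundary were known, among nonabelian $L$-monoids, only in the Godement–Jacquet case. See [G2, §10].

### 1.3 Results

Let $\Theta$ be a face of $C$. Choose a cocharacter $\lambda$ in its relative interior that is fixed by the stabilizer of $\Theta$ in $W$. Let $Q=LU$ be the parabolic attached to $\lambda$: the Levi $L$ is the centralizer of $\lambda$, and the roots of $U$ are those positive on $\lambda$. Let $\delta$ be its modulus character and put $e_\Theta=\lim_{t\to0}\lambda(t)$. Let $\rho_\Theta$ be the representation of $\hat L$ on the weight spaces of $V$ with weights in $\Theta$.

**Theorem A.** *Assume (T).*

1. *$\mathcal S_\rho(G)$ consists exactly of the smooth $f\in L^2(G)$ such that $f$ and $\mathcal Ff$ have relatively compact support in $X_\rho(F)$.*
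2. *$\mathcal S_\rho(G)$ is stable under multiplication by locally constant functions on $X_\rho(F)$. It is therefore the space of compactly supported sections of a sheaf on $X_\rho(F)$.*
3. *Every point in the closure of $G$ lies in some $Ge_\Theta G$. The map $f\mapsto\delta^{-1/2}f|_L$ identifies the germs at $e_\Theta$ of functions in $\mathcal S_\rho(G)$ with the germs at $e_\Theta$ of functions in $\mathcal S_{\rho_\Theta}(L)$.*

Now let $k$ be a global function field and $\psi$ a nontrivial character of $\mathbb A/k$. Let $\mathcal S$ be the restricted tensor product of the local Schwartz spaces with respect to the basic functions.

**Theorem B.** *Let $G=GL_2$ and $\rho=\operatorname{Sym}^n\otimes\det^m$, with $n\ge1$ and $n+2m>0$. There is a $G(k)\times G(k)$-equivariant family of linear forms $\mathrm{ev}_x$ on $\mathcal S$, indexed by $x\in X_\rho(k)$, such that:*

1. *$\mathrm{ev}_x(\otimes f_v)$ depends only on the germs of the $f_v$ at $x$;*
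2. *$\mathrm{ev}_x(f)=f(x)$ for $x\in G(k)$;*
3. *for every $f\in\mathcal S$ there is an equality of finite sums*
$$\sum_{x\in X_\rho(k)}\mathrm{ev}_x(f)=\sum_{x\in X_\rho(k)}\mathrm{ev}_x(\mathcal Ff).$$

Theorem B is unconditional. The left side reduces to $\sum_{x\in G(k)}f(x)$ when one $f_v$ has compact support in $G(k_v)$. It is thus a Fourier-invariant functional of the kind conjectured in [BK, §1]. The form $\mathrm{ev}_0$ is constructed from residues, and we do not claim that it is unique. We do not prove the full Poisson formula in higher rank or over number fields.

The idea for Theorem A is to replace the spectral definition by the vanishing of a principal-value Fourier integral. This condition passes in both directions between $G$ and $L$, without any knowledge of the Jacquet modules of discrete series.

## 2. Asymptotics and supports

Let $\mathcal H=C_c^\infty(G)$ and $K_0=G(\mathfrak o)$. The letter $K$ denotes a principal congruence subgroup of positive level, with idempotent $e_K$ and Hecke algebra $\mathcal H_K$. For a subgroup $H$ put $K_H=K\cap H$.

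For $g\in K_0\lambda(\varpi)K_0$, let $[g]\subset\mathfrak a$ be the convex hull of $W\lambda$. Then $[gg']\subset[g]+[g']$ and $[g^{-1}]=-[g]$. For a Levi subgroup $L\supset T$ define $[l]_L\subset[l]$ in the same way. The $W_L$-fixed point $H_L(l)$ of $[l]_L$ is additive in $l$.

The Bernstein center $\mathcal Z(G)$ consists of the invariant distributions $z$ with $z*\mathcal H\subset\mathcal H$. Equivalently, it consists of the functions of the cuspidal support that are polynomial in unramified twists.

Let $Q=LU$ be a parabolic with $T\subset L$, with opposite $\bar Q=L\bar U$. An element $z$ acts on normalized Jacquet modules $J_Q(E)$ through the element $z_L\in\mathcal Z(L)$ given by $z_L(\sigma)=z(\operatorname{Ind}\sigma)$. See [Re] for these facts.

Call $l\in L$ *$R$-deep* if every root of $U$ is at least $R$ on $[l]_L$. Normalize measures so that $K_U$ and $K_{\bar U}$ have volume one and $dg=\delta(l)^{-1}du\,dl\,d\bar u$.

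The following is Bernstein's asymptotics map, also studied in [BeK, SV].

**Lemma 2.1.** *There is a degree-preserving multiplicative linear map $\beta:\mathcal H_{K_L}(L)\to\mathcal H_K$, and a number $R\ge0$, with these properties.*

- *(a) $z*\beta(h)=\beta(z_L*h)$ for $z\in\mathcal Z(G)$.*
- *(b) If $h$ is supported on $R$-deep elements, then $\beta(h)$ is supported on $K_ULK_{\bar U}$, and there $\beta(h)(ul\bar u)=\delta(l)^{1/2}h(l)$.*
- *(c) For every smooth representation $E$ there is a decomposition $E^K\cong E_0\oplus J_Q(E)^{K_L}$ in which $\beta(h)$ acts as $0\oplus h$.*

*Proof.* Choose a $1$-deep element $a$ in the center of $L$. Bernstein's stabilization theorem [Re, VI.9.1] gives an $N$ such that, for every smooth $E$, the projection $p:E^K\to J_Q(E)^{K_L}$ restricts to an isomorphism on $(e_Kae_K)^NE^K$. Let $s$ be the inverse of this isomorphism.

The operator $s\circ h\circ p$ is natural in $E$, so it is given by a unique $\beta(h)\in\mathcal H_K$. Multiplicativity, (a) and (c) follow. Compatibility with twisting by powers of $|\nu|$ shows that $\beta$ preserves degrees.

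If $l$ is $0$-deep, the Iwahori factorization gives
$$KlK=K_UK_LlK_LK_{\bar U},\qquad e_Kae_Kle_K=e_Kale_K,\qquad p\circ e_Kle_K=\delta(l)^{1/2}e_{K_L}le_{K_L}\circ p .$$
If $a^{-N}l$ is $0$-deep, it follows that $\beta(e_{K_L}le_{K_L})=\delta(l)^{-1/2}e_Kle_K$. Comparing volumes gives (b). ∎

From now on *deep* means $R$-deep. For any bi-$K$-invariant function $f$, define a bi-$K_L$-invariant function $\operatorname{As}f$ on $L$ by
$$\int_L(\operatorname{As}f)\,h=\int_Gf\,\beta(h).$$
The map $\operatorname{As}$ preserves degrees and pointwise convergence. Since induction commutes with contragredients, $(z^\vee)_L=(z_L)^\vee$. Hence
$$\operatorname{As}(z*f)=z_L*\operatorname{As}f,\qquad \operatorname{As}f(l)=\delta(l)^{-1/2}f(l)\quad\text{for deep }l.\tag{1}$$

Let $\Sigma\subset\mathfrak a$ be compact, convex and $W$-invariant. A function is *supported in $\Sigma$* if $[g]\subset\Sigma$ for all $g$ in its support. An element $z\in\mathcal Z(G)$ has *type $\Sigma$* if every $z_L$ is supported on $H_L^{-1}(\Sigma)$.

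Here is the example we need. Suppose the weights of a representation of $\hat G$ lie in $\Sigma$. Form $\det(1-t\,\varphi_\pi(\mathrm{Fr}))$ on this representation, or on its inertia invariants. By (P1) and (P2), the coefficient of $t^i$ lies in $\mathcal Z(G)$. On $L$ it is a sum of terms that transform under unramified twists by sums of $i$ weights. So it has type $i\Sigma$.

**Lemma 2.2.** *Let $z_i$ have type $i\Sigma$ for $1\le i\le d$, and let $h\in\mathcal H$. There is a bounded set $\Sigma_0$ such that every $z_{i_1}\cdots z_{i_j}*h$ is supported in $\Sigma_0+(i_1+\dots+i_j)\Sigma$.*

*Proof.* Fix a $W$-invariant inner product and a $K$ with $h\in\mathcal H_K$. Let $\Sigma_0=B_0+\operatorname{conv}(W\lambda_1)$. Here $B_0$ is a ball about $0$ in which $h$ is supported, and $\lambda_1$ is a large multiple of the sum of the positive coroots.

Suppose that $g\in\mathcal H_K$ is supported in $\Sigma_0+n\Sigma$. It suffices to show that $z_i*g$ is supported in $\Sigma'=\Sigma_0+(n+i)\Sigma$. If it is not, then after translating $g$ by $K_0\times K_0$ we have $(z_i*g)(x)\ne0$ for some $x=\lambda(\varpi)$ with $\lambda\notin\Sigma'$.

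Let $\lambda'$ be the point of $\Sigma'$ nearest to $\lambda$, and put $\omega=\lambda-\lambda'$. Since $z_i*e_K$ has compact support, $|\omega|$ is bounded independently of $g$, $n$ and $\lambda_1$. Let $Q=LU$ be the parabolic attached to $\omega$.

The point $\lambda'$ maximizes $(\omega,\cdot)$ on $\Sigma'$. It is therefore a sum of maximizers on the three summands of $\Sigma'$. A root $\alpha$ of $U$ is nonnegative at any maximizer on a $W$-invariant set, as one sees by applying $s_\alpha$. It is thus large at the maximizing vertices of $\operatorname{conv}(W\lambda_1)$. So $x$ is as deep as we wish once $\lambda_1$ is large enough.

By (1), $(z_{i,L}*\operatorname{As}g)(x)\ne0$. This convolution involves only values of $\operatorname{As}g$ within a fixed distance of $x$, hence only values at deep elements. So there is an $l\in L$ with $g(l)\neq0$ and $H_L(x)-H_L(l)\in i\Sigma$. This gives $H_L(x)\in\Sigma'$. But $(\omega,H_L(x))=(\omega,\lambda)>(\omega,\lambda')$, a contradiction. ∎

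The next lemma is a form of the bounded-support property in [BeK].

**Lemma 2.3.** *Let $Q=LU$ be attached to a cocharacter $\lambda$, and let $g\in\mathcal H_K$. There is a bounded set $\Sigma_1$ such that*
$$\operatorname{As}g(l)\ne0\quad\Longrightarrow\quad [l]_L\subset\Sigma_1+\sum_{w\in W}\mathbb R_{\ge0}(w\lambda-\lambda).$$

*Proof.* Put $a=\lambda(\varpi)$, $\Sigma=\operatorname{conv}(W\lambda)$ and $\beta_n=\beta(a^{-n}e_{K_L})$. Consider the characteristic polynomial of Frobenius on the irreducible representation of $\hat G$ with extreme weight $-\lambda$. Let $d$ be its degree. Its coefficients $z_i$ have type $-i\Sigma$.

By (P2), the element $a^{-1}\in\mathcal Z(L)$ is a root of this polynomial. Hence $\beta_n$ is a linear combination of monomials in the $z_i$ of weight $n-j$ applied to $\beta_j$, for $0\le j<d$. By Lemma 2.2, $\beta_n$ is supported within a fixed distance of $-n\Sigma$.

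Take $n$ so large that $la^n$ is deep. Then $\beta(e_{K_L}le_{K_L})$ is a multiple of $e_Kla^ne_K*\beta_n$. If its support meets that of $g$, then
$$[l]_L+n\lambda\subset[la^n]\subset\Sigma_1+n\Sigma$$
for a bounded set $\Sigma_1$ independent of $l$ and $n$. Subtract $n\lambda$. ∎

## 3. Regular functions

Define elements of $\mathcal Z(G)$, using the semisimple parameters, by
$$P(\pi)=L(\tfrac12,\rho\varphi_\pi)^{-1},\qquad \tilde P(\pi)=L(\tfrac12,\rho^\vee\varphi_\pi)^{-1},\qquad \epsilon(\pi)=\epsilon(\tfrac12,\rho\varphi_\pi,\psi).$$
The element $\epsilon$ is a unit. The terms of $P-1$ have positive degree, and those of $\tilde P-1$ have negative degree. We always expand $P^{-1}$ in increasing degrees. We expand $\tilde P^{-1}$ and $\gamma=\epsilon P\tilde P^{-1}$ in decreasing degrees.

Let $\mathcal H^+$ be the space of smooth functions $f$ whose truncations $f_{\le j}=f\cdot 1_{\deg\le j}$ all have compact support.

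**Definition.** A function $f\in\mathcal H^+$ is *regular* if, for some $N$,
$$\lim_{j\to\infty}(\gamma*f_{\le j})(x)=0\qquad\text{whenever }\deg x\ge N.$$
Let $\mathcal R(G,\rho)$ be the space of regular functions.

This definition does not use (T). The space contains $\mathcal H$ and is stable under left and right translation. Hence it is stable under $\mathcal Z(G)$.

Suppose $f$ is regular. Applying $\epsilon^{-1}\tilde P$ to the defining limit shows that $P*f$ vanishes in large degrees. Therefore
$$f=P^{-1}*h\quad\text{with }h\in\mathcal H.\tag{2}$$
By Lemma 2.2, $f$ is supported within a bounded distance of $C$. So its support is relatively compact in $X_\rho(F)$. Conversely, a smooth function with relatively compact support in $X_\rho(F)$ lies in $\mathcal H^+$, because $\nu>0$ on $C\setminus\{0\}$.

**Proposition 3.1.** *Assume (T). For a smooth function $f$ the following are equivalent.*

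- *(a) $f\in\mathcal S_\rho(G)$.*
- *(b) $f\in\mathcal R(G,\rho)\cap L^2(G)$.*
- *(c) $f\in L^2(G)$, and $f$ and $\mathcal Ff$ have relatively compact support in $X_\rho(F)$.*

*Proof.* We use the Plancherel theorem [Wa] and write $\hat f$ for the operator-valued Fourier transform. At a fixed level, only finitely many families $\operatorname{Ind}(\sigma\xi)$ occur. The decomposition of $f$ by degree corresponds to the Fourier expansion of $\hat f$ under twisting by $|\nu|^{it}$.

On each family let $\mathcal L=L(\frac12,\sigma\xi,\rho)$ be the $L$-factor of the tempered parameter. It is a product of factors $(1-c\,m(\xi))^{-1}$, with $|c|<1$ and $m$ a monomial of positive degree. The product $P\mathcal L$ is a polynomial. Since $\gamma$-factors depend only on the semisimplification, $\gamma=\epsilon_0\bar{\mathcal L}/\mathcal L$ for a monomial $\epsilon_0$.

So the expansion of $\gamma$ in decreasing degrees converges uniformly on the unitary family. Thus $\Gamma g=\gamma*g$ for $g\in\mathcal H$. If $f\in\mathcal H^+\cap L^2$, then $\gamma*f_{\le j}\to\Gamma f$ in $L^2$, and hence pointwise. Such an $f$ is therefore regular exactly when $\Gamma f$ vanishes in large degrees. This proves (c)⇒(b).

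Assume (b), and take $h$ as in (2). Then $\tilde P*\Gamma f=\epsilon*h$, so $\Gamma f=\tilde P^{-1}*\epsilon*h$. Lemma 2.2 gives (c). Next, consider
$$\hat f/\mathcal L=\widehat{\Gamma f}/(\epsilon_0\bar{\mathcal L}).$$
The left side has polynomial homogeneous components, which vanish in low degrees. The components of the right side vanish in high degrees. So both sides are polynomial. In particular $\hat f$ is smooth, so $f\in\mathcal C(G)$ by [Wa]. This gives (a).

Assume (a). Then $f$ vanishes in low degrees and $\Gamma f$ in high degrees. The function $P*f$ has polynomial Fourier transform, so it is supported on finitely many cosets of $G^1$. It has compact support on each, so it lies in $\mathcal H$. Hence $f=P^{-1}*(P*f)\in\mathcal H^+$, and (b) follows. ∎

This proves Theorem A(1).

## 4. Locality

### 4.1 The boundary

A *chart* for $(G,\rho)$ is an algebraic representation $r:G\to GL(Y)$ whose weights generate the dual cone $C^\vee$. A closed embedding of the monoid $X_\rho$ into some $\operatorname{End}Y$ gives a chart. Fix a chart.

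Let $\Theta$, $\lambda$ and $Q=LU$ be as in §1.3. Write $Y=Y_0\oplus Y_+$, according as the $\lambda$-weight is zero or positive. Then $e=\lim_{t\to0}r(\lambda(t))$ is the projection onto $Y_0$. Let $\chi$ be the character $\det(\,\cdot\,|Y_0)$ of $L$.

The weights of $Y_0$ generate the face of $C^\vee$ dual to $\Theta$. Hence $\chi\ge0$ on $C$, with equality exactly on $\Theta$. In particular, $r|_L\oplus\chi^{-1}$ is a chart for $(L,\rho_\Theta)$.

If $w\lambda\in\Theta$, then $w\Theta=\Theta$ and so $w\lambda=\lambda$. This gives the first inequality below, and taking $w=s_\alpha$ gives the second:
$$\langle\chi,w\lambda-\lambda\rangle>0\ \text{ if }w\lambda\ne\lambda,\qquad \langle\chi,\alpha^\vee\rangle<0\ \text{ for the roots $\alpha$ of $U$.}\tag{3}$$

Call $\operatorname{val}\chi(l)$ the *height* of $l$. Write $h^{(d)}$ for the part of a function $h$ in height $d$. Lemma 2.3 and (3) give:
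$$\text{for }g\in\mathcal H_K,\ \operatorname{As}g\text{ has compact support on each set }\{\text{height}\le d\}.\tag{4}$$

**Lemma 4.1.**

- *(a) Every point in the closure of $r(G)$ has the form $r(k_1t)\,e\,r(k_2)$, for some face $\Theta$, some $k_1,k_2\in K_0$ and some $t\in T$.*
- *(b) If $r(g_i)\to r(t)e$, then eventually $g_i=u_il_i\bar u_i$, with $u_i,\bar u_i\to1$ and $r(l_i)\to r(t)e$. The $l_i$ are eventually deep and have the same height as $t$.*

*Proof.* (a) By the Cartan decomposition and compactness, it suffices to consider a convergent sequence $r(\lambda_i(\varpi))$. On $\lambda_i$, each weight of $Y$ is eventually constant or tends to $+\infty$. For $j\gg i\gg0$, the difference $\lambda_j-\lambda_i$ is killed by the weights of the first kind and is positive on the others. So it lies in $C$. Take $t=\lambda_i(\varpi)$, and let $\Theta$ be the face having $\lambda_j-\lambda_i$ in its relative interior.

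(b) The stabilizers of $Y_0$ and $Y_+$ contain $\bar Q$ and $Q$ respectively. They equal these groups, since by (3) no reflection in a root of $U$ fixes $\chi$. So the compact spaces $G/\bar Q$ and $G/Q$ embed in Grassmannians.

We have $r(g_i)Y_0\to Y_0$ and $r(g_i)^{-1}Y_+=\ker(e\,r(g_i))\to Y_+$. This gives the factorization, with $u_i,\bar u_i\to1$. It follows that $r(l_i)\to r(t)e$ and $\chi(l_i)\to\chi(t)$.

On $[l_i]_L$, the weights of $Y_0$ stay bounded and those of $Y_+$ tend to $+\infty$. Let $\alpha$ be a root of $U$. Then $s_\alpha\chi=\chi-\langle\chi,\alpha^\vee\rangle\alpha$ is a sum of weights of $Y$. At least one of them occurs in $Y_+$, since the sum is positive on $\lambda$. By (3), $\alpha\to+\infty$ on $[l_i]_L$. ∎

### 4.2 Passing between $G$ and $L$

Write $\rho|_{\hat L}=\rho_\Theta\oplus\rho'$. Correspondingly $P_L=P_\Theta P'$ and $\gamma_L=\gamma_\Theta\gamma'$, where $\gamma'=\epsilon'P'\tilde P'^{-1}$. The factors $P_\Theta$ and $\gamma_\Theta$ have height zero. The terms of $P'-1$ have positive height, and those of $\tilde P'-1$ have negative height.

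**Proposition 4.2.**

- *(a) If $f\in\mathcal R(G,\rho)$ is bi-$K$-invariant, then $(\operatorname{As}f)^{(d)}\in\mathcal R(L,\rho_\Theta)$ for every $d$.*
- *(b) If $h\in\mathcal R(L,\rho_\Theta)$ is bi-$K_L$-invariant, then $\beta(h)$, defined degree by degree, lies in $\mathcal R(G,\rho)$.*

*Proof.* (a) Put $A=\operatorname{As}f$. By (1) and (2), $A=P_\Theta^{-1}*P'^{-1}*\operatorname{As}g$ for some $g\in\mathcal H_K$. By (4), each $A^{(d)}$ lies in $\mathcal H^+(L)$, and $A^{(d)}=0$ for $d\ll0$.

Apply $\operatorname{As}$, and then $\epsilon'^{-1}\tilde P'$, to the limit that defines regularity of $f$. We find that $P'*\gamma_\Theta*A_{\le j}\to0$ pointwise in large degrees. The part of this expression in height $d$ is the finite sum
$$\gamma_\Theta*A^{(d)}_{\le j}+\sum_{i>0}P'^{(i)}*\gamma_\Theta*A^{(d-i)}_{\le j}.$$
By induction on $d$, the terms with $i>0$ tend to zero in large degrees. So does the first term, and $A^{(d)}$ is regular.

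(b) By (2) for $L$, the function $h$ is supported in finitely many heights. The functions $h_j=\gamma_\Theta*h_{\le j}$ are supported in those same heights. They tend to zero pointwise in degrees at least $N$, for some $N$.

For $x\in G$ put $A_x=\operatorname{As}(e_Kxe_K)$. Then
$$(\gamma*\beta(h)_{\le j})(x)=\int_L(\gamma'*h_j)\,A_x=\int_Lh_j\cdot(\gamma'^\vee*A_x).$$
At level $K_L$, the series $\gamma'^\vee$ has only finitely many terms below any given height. Its degrees are at least $-c$, for a constant $c$.

By (4), the restriction of $\gamma'^\vee*A_x$ to the heights of $h$ has compact support. It lies in degrees at least $\deg x-c$. So the integral tends to zero whenever $\deg x\ge N+c$. ∎

### 4.3 The induction

**Theorem 4.3.** *Let $r$ be a chart, let $\phi$ be locally constant on $\operatorname{End}Y$, and let $f\in\mathcal R(G,\rho)$. Then $(\phi\circ r)f\in\mathcal R(G,\rho)$. This does not require (T).*

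*Proof.* We induct on $\dim\rho$ and write $\phi f$ for $(\phi\circ r)f$. Since $r(\operatorname{supp}f)$ is bounded, we may assume that $\phi$ has compact support. Choose $K$ fixing $\phi$ and $f$ on both sides.

*Step 1: the face $C$ itself.* Its projection $e_C$ commutes with $r(G)$. Put $\phi_0(x)=\phi(xe_C)$. We show that $\phi_0f$ is regular.

The span of $C$ is a rational $W$-stable subspace of $\mathfrak a$. It is therefore the cocharacter space of a maximal torus $T_1$ of a split connected normal subgroup $G_1\subset G$. Choose a complementary normal subgroup $G_2$, so that $G_1\times G_2\to G$ is a central isogeny.

The representation $\rho$ factors through $\hat G_1$. It thus defines elements $P_1,\tilde P_1,\epsilon_1$ of $\mathcal Z(G_1)$. By (P3) these are invariant under conjugation by $G$. Viewed as distributions on $G$, they therefore lie in $\mathcal Z(G)$. By (P3) again, they act on each irreducible representation of $G$ by the same scalars as $P,\tilde P,\epsilon$. So every term of $\gamma$ is supported on $G_1$.

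The torus $T_1$ acts trivially on $e_CY$, and hence so does $G_1$. Thus $\phi_0\circ r$ is $G_1$-invariant, and
$$\gamma*(\phi_0f)_{\le j}=\phi_0\cdot(\gamma*f_{\le j}).$$
So $\phi_0f$ is regular. If $\rho=0$, then $\phi_0=\phi$, which starts the induction.

*Step 2: proper faces.* The function $\phi-\phi_0$ vanishes near all the points of Lemma 4.1(a) with $\Theta=C$. By compactness, $(\phi-\phi_0)f$ is a finite sum of functions $\phi_if$, where each $\phi_i$ is supported in a small neighborhood of a point $r(k_1t)\,e\,r(k_2)$ belonging to a proper face.

Since $K_0$ normalizes $K$, we may treat each term with $k_1=k_2=1$. By Lemma 4.1(b), the neighborhood can be chosen so that $\phi_i\circ r$ is supported on
$$K_U\cdot\{l\in L:\ l\text{ is deep and has height }d\}\cdot K_{\bar U},$$
where $d$ is the height of $t$. This set is bi-$K$-invariant. Averaging the $\phi_i$ over $K\times K$ does not change $\sum\phi_if$, so we may also assume that $\phi_i$ is bi-$K$-invariant.

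By Lemma 2.1(b) and (1),
$$\phi_if=\beta(h),\qquad h=(\phi_i\circ r)|_L\cdot(\operatorname{As}f)^{(d)}.\tag{5}$$
Since $\dim\rho_\Theta<\dim\rho$, Proposition 4.2(a) and the induction hypothesis show that $h$ is regular. By Proposition 4.2(b), so is $\phi_if$. ∎

### 4.4 Proof of Theorem A(2) and A(3)

Use a chart given by a closed embedding of $X_\rho$. A locally constant function on a compact subset of $X_\rho(F)$ extends to a bounded locally constant function on $\operatorname{End}Y$. Multiplication by it preserves $L^2$ and, by Theorem 4.3, regularity. Proposition 3.1 now gives A(2).

The first assertion of A(3) is Lemma 4.1(a). Let $f\in\mathcal S_\rho(G)$, and let $\Omega$ be a small compact open neighborhood of $e$. Then
$$1_\Omega\,\delta^{-1/2}f|_L=1_\Omega\,(\operatorname{As}f)^{(0)}.$$
This function is regular, by Proposition 4.2(a) and Theorem 4.3. It is square integrable because $f$ is. So the map on germs is well defined. It is injective by Lemma 4.1(b).

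Conversely, let $h\in\mathcal S_{\rho_\Theta}(L)$ be bi-$K_L$-invariant. Choose a bi-$K_L$-invariant $\Omega$ containing only deep elements of $L$. Then $\beta(1_\Omega h)$ is regular, by Theorem 4.3 and Proposition 4.2(b). By Lemma 2.1(b) it is square integrable, and it maps to the germ of $h$. ∎

**Example.** Suppose $\Theta$ is a ray containing a single weight $\mu$, of multiplicity one. By (P2), $P_\Theta=1-q^{-1/2}\mu(\varpi)e_{\mu(\mathfrak o^\times)}$. So for every $f\in\mathcal S_\rho(G)$,
$$|a|^{-1/2}(\delta^{-1/2}f)(\mu(a))\ \text{ is constant for small }a\in F^\times.\tag{6}$$

## 5. Proof of Theorem B

### 5.1 The spectral expansion

Let $B=TU$ be the upper triangular Borel subgroup of $G=GL_2$, with coroot $\alpha^\vee=(1,-1)$ and reflection $w$. The weights of $\rho$ are $\mu_i=(m+n-i,\,m+i)$ for $0\le i\le n$. Put $e=\lim_{a\to0}\mu_n(a)$. The parabolic attached to the ray of $\mu_n$ is $\bar B$.

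For a quasi-character $\tau$ of $T(k)\backslash T(\mathbb A)$, let $I_\tau$ be the normalized induced representation. Put
$$\eta=\tau\circ\alpha^\vee,\qquad \tau_i=\tau\circ\mu_i=\tau_0\eta^{-i},\qquad L(\tau)=\prod_iL(\tfrac12,\tau_i).$$
The poles of $L(\tau)$ are simple and lie along the divisors $H_i^\pm=\{\tau_i=|\cdot|^{\pm1/2}\}$. Call $H_i^\pm$ *inner* if $0<i<n$. The product $L^v(\tau)$, with the Euler factor at one place $v$ removed, has poles only along the $H_i^+$. Put $Z=\{\eta=|\cdot|\}$.

We use the following standard results.

- A cuspidal representation $\pi$ has essentially tempered local components. It corresponds, compatibly at every place, to an irreducible pure two-dimensional $\ell$-adic representation $\sigma_\pi$ of the Weil group (Drinfeld; see [La1]).
- Eisenstein series and the intertwining operator $M(\tau)$ are rational in $\tau$. For $\operatorname{Re}\eta\ge0$ their only pole is simple and lies along $Z$. The Eisenstein series vanish on $\{\eta=1\}$. See [MW].
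- The global $L$-functions satisfy their functional equations, and Hecke $L$-functions satisfy Weil's Riemann hypothesis.

Let $f\in\mathcal S$, and let $\pi$ be cuspidal or equal to some $I_\tau$. The operator $\pi(f)$ converges after twisting by $|\det|^s$ with $\operatorname{Re}s\gg0$. It equals $L(\frac12,\pi,\rho)$ times a polynomial. By the functional equation, $\pi((\mathcal Ff)^\vee)$ is the expansion of the same rational function for $\operatorname{Re}s\ll0$.

Put $\vartheta(f)=\sum_{x\in G(k)}f(x)$. Choose a compact open subgroup $K\subset G(\mathbb A)$ fixing $f$ on both sides. Let $\Delta(g)=\sum_{x\in G(k)}e_K(xg)$, so that $\vartheta(f)=\int f\Delta$.

In each degree, the $K$-invariant functions orthogonal to all pseudo-Eisenstein series are the cusp forms. These form a finite-dimensional space of compactly supported functions. So $\Delta$ is the sum of a compactly supported cuspidal function and a pseudo-Eisenstein series, with polynomial data $\theta_\tau\in I_\tau^K$.

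The pseudo-Eisenstein series contributes to $\vartheta(f)$ the integral of
$$\Phi_f(\tau)=E(I_\tau(f)\theta_\tau)(1)=\langle I_\tau(f)\theta_\tau,\theta_{\tau^{-1}}\rangle+\langle M(\tau)I_\tau(f)\theta_\tau,\theta_{w\tau^{-1}}\rangle\tag{7}$$
over a contour with $\operatorname{Re}\eta=2$ and $\operatorname{Re}\tau_0\gg0$. For $\vartheta(\mathcal Ff)$ one integrates the same function with $\operatorname{Re}\tau_0\ll0$.

Let $\Psi_f(\tau)=\Phi_f(\tau)+\Phi_f(w\tau)$. Let $\mathcal K_\tau\in I_\tau\otimes I_{\tau^{-1}}$ be the kernel of $I_\tau(f)$. Up to a fixed constant,
$$\Psi_f(\tau)=(E\otimes E)(\mathcal K_\tau)(1,1).$$
The residue of $\Phi_f$ along $Z$ is a constant times the scalar by which $f$ acts on the one-dimensional quotient of $I_\tau$. Both $\Psi_f$ and this residue are independent of $K$ and $\theta$. Both are $G(k)\times G(k)$-invariant in $f$.

Replacing $f$ by $\mathcal Ff$ amounts to the substitution $\tau\mapsto w\tau^{-1}$. This fixes $\eta$ and exchanges $H_i^-$ with $H_{n-i}^+$. On cuspidal representations the corresponding substitution is the contragredient. We refer to this as *symmetry*.

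For $H=H_i^\pm$, let $[H,c]$ be the jump in $\int\Psi_f$ as $\operatorname{Re}\tau_0$ increases across $H$, with $\operatorname{Re}\eta=c$ fixed. It is the integral of the residue of $\Psi_f$ along $H$. It is independent of $c$ for large $c$, and we then write $[H,\infty]$. Define
$$\vartheta_1(f)=-[H_n^-,\infty].$$
By symmetry, $\vartheta_1(\mathcal Ff)=[H_0^+,\infty]$.

### 5.2 The orbit of $e$

For $f=\otimes f_v$, let $S(f)\subset X_\rho(\mathbb A)$ be the product of the closures of the supports of the $f_v$. This set is compact, since $b_v$ is supported on integral points [Li, §3.3].

**Lemma 5.1.** *If $S(f)$ does not meet $G(k)\,e\,G(k)$, then $\vartheta_1(f)=0$.*

*Proof.* By (6), applied to translates of $f_v$, we may define
$$\bar f_v(t)=\lim_{a\to0}|a|^{-1/2}(\delta_B^{1/2}f_v)(t\mu_n(a)),\qquad t\in T(k_v).$$
This vanishes if $f_v$ vanishes near $te$. Also $\bar b_v(1)=1$. Put $\bar f=\otimes\bar f_v$ and $f^{x,y}(g)=f(x^{-1}gy)$. For $\tau\in H_n^-$ set
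$$A_\tau(x,y)=\int_{T(\mathbb A)/\mu_n(\mathbb A^\times)}\overline{f^{x,y}}(t)\,\tau(t)\,dt .$$

This converges absolutely for $\operatorname{Re}\eta\gg0$. Indeed, at a single place the integral equals that of $(P'^{-1}*\operatorname{As}h)\,\tau$ over $T(k_v)$, for some $h\in\mathcal H$. By Lemma 2.3, $\operatorname{As}h$ is supported near the ray of $\alpha^\vee$. It grows at most exponentially, because $\beta$ is multiplicative.

For $b_v$, bound the coefficients by weight multiplicities, as in [Li, Proposition 3.3.1]. The integral of the absolute value is then at most $\prod_{j=1}^n(1-q_v^{-j\operatorname{Re}\eta})^{-1}$, so the Euler product converges. Since $f$ is smooth and $\mu_n(a)$ contracts $\bar U$, we have $A_\tau\in I_\tau\otimes\operatorname{Ind}_{\bar B}^G\tau^{-1}$.

The kernel of $I_\tau(f)$ is
$$\mathcal K_\tau(x,y)=\int_{T(\mathbb A)}\int_{U(\mathbb A)}f(x^{-1}tuy)\,\delta_B^{1/2}(t)\,\tau(t)\,du\,dt .$$
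Consider one local factor, and let $t=t_0\mu_n(a)$ with $a\to0$. The variable $u$ stays in a fixed compact set. This is because $f_v$ has bounded support in $X_\rho(k_v)$ and $u\mapsto eu$ is a nonconstant polynomial map. So the limit defining $\bar f_v$ commutes with the integral over $U(k_v)$.

Divide the local factor by $L_v(\frac12,\tau_n)$ and restrict to $H_n^-$. The integral along $\mu_n(k_v^\times)$ then telescopes to this limit. It follows that the residue of $\mathcal K_\tau$ along $H_n^-$ is a constant times the intertwining integral $\int_{U(\mathbb A)}A_\tau(x,uy)\,du$.

By the functional equation of Eisenstein series, the residue of $\Psi_f$ is a constant times the absolutely convergent sum
$$\sum_{x\in B(k)\backslash G(k)}\ \sum_{y\in\bar B(k)\backslash G(k)}A_\tau(x,y).$$
The contour in $H_n^-$ is a coset of the unitary dual of $T(k)\mu_n(\mathbb A^\times)\backslash T(\mathbb A)$. Fourier inversion therefore expresses $\vartheta_1(f)$ through the values $\overline{f^{x,y}}(t)$ with $x,y\in G(k)$ and $t\in T(k)$. Each of these vanishes unless $x^{-1}tey\in S(f)$. ∎

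### 5.3 Two local facts

**Lemma 5.2.** *Suppose $f_v$ vanishes near $0$. Let $\pi_v$ be irreducible or a principal series, and consider $(\pi_v|\det|^s)(f_v)$ at $s=0$.*

- *There is no pole unless $J_{\bar B}(\pi_v)$ has a character $\xi$ with $\xi\circ\mu_n=|\cdot|^{-1/2}$.*
- *The pole is at most double.*
- *It is at most simple unless $J_{\bar B}(\pi_v)$ has two equal characters.*

*Proof.* By (5), $f_v$ is the sum of an element of $\mathcal H$ and finitely many translates of functions $\beta(P_\Theta^{-1}*h)$. Here $\Theta$ is the ray of $\mu_n$ and $h\in\mathcal H(T)$. By Lemma 2.1(c), the pole is bounded by that of $P_\Theta^{-1}$ on the Jacquet module. This module has dimension at most two, and it is semisimple if its characters are distinct. ∎

Normalizing the local intertwining operators, we have, up to an invertible monomial,
$$M(w\tau)I_{w\tau}(f)=\frac{L(1,\eta)}{L(0,\eta)}\,L(\tau)\bigotimes_vQ_v(\tau),\qquad Q_v(\tau)=\frac{N_v(w\tau)I_{w\tau}(f_v)}{L_v(\tau)}.\tag{8}$$
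For almost all $v$, $Q_v$ is the projection to the spherical line. The only pole of $N_v(w\tau)$ is simple and lies along $\eta_v=|\cdot|_v$. Its residue factors through the Steinberg quotient of $I_{w\tau_v}$.

Near a point $p$, use coordinates defined by $\tau_i=\tau_i(p)|\cdot|^{s_i}$ and $\eta=\eta(p)|\cdot|^y$. Thus $s_i=s_0-iy$ for each index $i$.

**Lemma 5.3.** *If $p\in H_j^-$ with $j\ge1$, then $Q_v=Q'+Q''s_j/y$ with $Q'$ and $Q''$ holomorphic at $p$.*

*Proof.* We may assume $\eta_v(p)=|\cdot|_v$. The $\rho$-factor of the Steinberg quotient is $L_v(\frac12,\tau_0)$, which is regular at $p$. By the definition of $\mathcal S_\rho$, the action of $f_v$ on this quotient is regular at $p$. But $L_v(\tau)^{-1}$ vanishes at $p$. So the holomorphic function $yQ_v$ vanishes at $p$, and it lies in the ideal generated by $y$ and $s_j$. ∎

### 5.4 The origin

Let $\mathcal N_0$ be the space of $G(k)\times G(k)$-invariant linear forms on $\mathcal S$ that vanish on $\otimes f_v$ whenever some $f_v$ vanishes near $0$. Put $\mathcal N=\mathcal N_0+\mathcal N_0\circ\mathcal F$ and
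$$D=(\vartheta+\vartheta_1)-(\vartheta+\vartheta_1)\circ\mathcal F.$$

**Proposition 5.4.** *$D\in\mathcal N$.*

*Proof.* We absorb the constant in the Haar measure into the residues. For $p\in H=H_i^\pm$, and for $p\in Z$, put respectively
$$\mathrm{res}(p,H)=\operatorname*{Res}_{y=0}\operatorname*{Res}_{s_i=0}\Psi_f,\qquad R(p)=\operatorname*{Res}_{s=0}\operatorname*{Res}_{y=0}\Phi_f .$$
Here $s$ is any one of the $s_i$. Integrating over a small torus with $|y|\ll|s|$ in both orders gives
$$\sum_{H\ni p}\mathrm{res}(p,H)=\operatorname*{Res}_{s=0}\operatorname*{Res}_{y=0}\Psi_f .\tag{9}$$

In the two integrals of (7), move $\operatorname{Re}\eta$ to $0$, picking up the residue along $Z$. Replace $\Phi_f$ by $\frac12\Psi_f$, and move $\operatorname{Re}\eta$ to $c=1/(3n)$. Now subtract the two expressions:
$$\vartheta-\vartheta\circ\mathcal F=D_{\rm cusp}+\tfrac12\sum_H[H,c]+\sum_{p\in Z}R(p).$$
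Here $D_{\rm cusp}$ is the sum of the residues in the cuspidal families.

Since $\Psi_f$ is $w$-invariant, $[H_0^-,c]=[H_n^-,-c]$ and $[H_n^+,c]=[H_0^+,-c]$. Therefore
$$D=D_{\rm cusp}+\tfrac12\sum_{H\text{ inner}}[H,c]+\sum_{p\in Z}R(p)-\sum_{H\in\{H_n^-,H_0^+\}}\ \sideset{}{'}\sum_{p\in H,\ \operatorname{Re}\eta\ge0}\mathrm{res}(p,H).\tag{10}$$
The prime gives weight $\frac12$ to the points with $\operatorname{Re}\eta=0$. Every term is $G(k)\times G(k)$-invariant, and for each $f$ only finitely many are nonzero. We treat them in turn.

**(i) Cuspidal terms.** Put $\mathcal V=\rho\sigma_\pi\otimes|\cdot|^{1/2}$. A pole at $\pi$ requires global invariants in $\mathcal V$ or in $\mathcal V^\vee\otimes|\cdot|$. By purity these cannot both occur. By symmetry, consider the first case.

Let $d$ be the dimension of the invariants. Since $\mathcal V$ is semisimple, the global $L$-function has a pole of order at most $d$. As $\sigma_\pi$ is irreducible, the invariants contain no nonzero pure power $u^n$. Every hyperplane contains such a power, so $d\le n-1$.

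Suppose $f_v$ vanishes near $0$. Let $j$ be the order of the pole of $\pi_v(f_v)$, and $d_v\ge d$ the order of the pole of the local $L$-factor. We claim that $d_v\ge d+j$. Assume $j>0$.

- If the Jacquet module has two equal characters, then $\mathcal V$ is unramified at $v$ with unipotent Frobenius. So $d_v=n+1\ge d+2\ge d+j$.
- Otherwise $j=1$, and the local Weil group fixes some nonzero $u^n$. For a principal series, Lemma 5.2 shows that we can take $u$ in one of the two eigenlines. For a twist of Steinberg, the pole is a pole of the $L$-factor, and we take $u$ in the kernel of the monodromy. Since $u^n$ is not globally invariant, $d_v\ge d+1$.

Now $\pi(f)$ is the product of $\pi_v(f_v)$, the partial $L$-function $L^v$, and a polynomial. By the claim it has no pole. So the residue lies in $\mathcal N_0$, and $D_{\rm cusp}\in\mathcal N$.

**(ii) Inner divisors.** Suppose $f_v$ vanishes near $0$. By Lemma 5.2, $I_\tau(f_v)$ is regular at a general point of an inner $H_i^-$. So is $L^v(\tau)$. Hence $I_\tau(f)$ has no pole along $H_i^-$.

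It follows that $[H_i^-,c]$ and all the forms $\mathrm{res}(p,H_i^-)$ lie in $\mathcal N_0$. By symmetry, the corresponding forms for an inner $H_i^+$ lie in $\mathcal N_0\circ\mathcal F$.

**(iii) Points of $Z$.** The points that contribute have $\tau_0=|\cdot|^{j-1/2}$ with $0\le j\le n+1$.

Let $j=0$. The one-dimensional quotient of $I_\tau$ has Jacquet module $\tau$ for $\bar B$, and $\tau_n=|\cdot|^{-n-1/2}$. By Lemma 5.2, a function $f_v$ vanishing near $0$ acts on this quotient without a pole. The function $L^v$ is also regular at $p$. So $R(p)\in\mathcal N_0$. The case $j=n+1$ is symmetric.

Let $1\le j\le n$. Then $p$ lies on $H_{j-1}^+$ and $H_j^-$, and on no other $H$. The first term of (7), evaluated at $w\tau$, has no pole along $y=0$.

For the second term use (8). The factor $1/L(0,\eta)$ is divisible by $y$. By Lemma 5.3, the term equals $y/(s_{j-1}s_j)$ times a polynomial in $s_j/y$ with holomorphic coefficients. Its homogeneous components have degree at least $-1$, while a double residue detects only degree $-2$. So (9) gives
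$$R(p)=\mathrm{res}(p,H_{j-1}^+)+\mathrm{res}(p,H_j^-).$$
The terms for $H_0^+$ and $H_n^-$ cancel the terms with $p\in Z$ in the last sum of (10). The others lie in $\mathcal N$ by (ii).

**(iv) Points $p\in H_n^-$ with $\operatorname{Re}\eta=0$.** Suppose $f_v$ vanishes near $0$. By (ii), the only possible poles of $\Psi_f$ near $p$ lie along $H_0^-$ and $H_n^-$. So $\mathrm{res}(p,H_n^-)=0$ unless $p\in H_0^-$. In that case the residue is a multiple of the value of $s_0s_n\Psi_f$ at $p$.

If $\eta(p)=1$, this value is zero because the Eisenstein series vanish.

If $\eta(p)\ne1$, we show that $I_\tau(f)$ has at most a simple pole on the line $y=0$, which again makes the value zero. If $\eta_v(p)\ne1$, this follows from Lemma 5.2. If $\eta_v(p)=1$, the local pole is at most double, and the factor $L^v(\frac12,\tau_{n-1})$ vanishes at $p$.

Thus $\mathrm{res}(p,H_n^-)\in\mathcal N_0$. The points of $H_0^+$ with $\operatorname{Re}\eta=0$ are symmetric.

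**(v) Points $p\in H_n^-\setminus Z$ with $\operatorname{Re}\eta>0$.** Apart from the $H_i^\pm$, the only possible poles of $\Psi_f$ near $p$ come from $1/L(0,\eta)$ and from the $Q_v$ in (8). Both disappear on $H_n^-$. Indeed, there $L(\frac12,\tau_{n-1})=L(0,\eta)$, and the $Q_v$ are regular by Lemma 5.3.

So $\mathrm{res}(p,H_n^-)=0$ unless $p\in H_i^+$ for some $i\le n-2$. In that case $\operatorname{Re}\eta=1/(n-i)<1$, so $i$ is unique and all the $N_v$ are regular at $p$.

Suppose $i>0$. If some $\mathcal Ff_v$ vanishes near $0$, then by (ii) both $I_\tau(f)/L(\tau)$ and $I_{w\tau}(f)/L(\tau)$ are divisible by $s_i$. The residue then vanishes. So $\mathrm{res}(p,H_n^-)\in\mathcal N_0\circ\mathcal F$. The points of $H_0^+\setminus(Z\cup H_n^-)$ with $\operatorname{Re}\eta>0$ are symmetric.

It remains to treat $p\in H_n^-\cap H_0^+$ with $n\ge2$. By (9), the two residues at $p$ in (10) add up to $\operatorname{Res}_s\operatorname{Res}_y\Psi_f$. This is zero unless $L(0,\eta)$ vanishes at $p$. By the Riemann hypothesis, such a zero forces $\operatorname{Re}\eta=\frac12$, and so $n=2$.

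In that case $\omega=\tau_1(p)$ satisfies $\omega^2=1$, and $\eta(p)=\omega|\cdot|^{1/2}$. The order $a$ of $L(\cdot,\omega)$ at $\frac12$ is even, because trivial and quadratic characters have root number $1$. Take $s=s_1$. The part of $\Psi_f$ with a pole along $y=0$ has the form
$$h(s,y)\,\frac{s^a}{(s^2-y^2)\,y^a},\qquad h\text{ holomorphic}.$$
By homogeneity, only $h(0,0)$ can contribute to the double residue. The fraction is even in $y$, so its residue in $y$ is zero.

This accounts for all the terms of (10). ∎

### 5.5 Conclusion

The identity $\gamma(\frac12,\pi,\rho,\psi)\,\gamma(\frac12,\pi^\vee,\rho,\psi)=\det(\rho\varphi_\pi)(-1)$ shows that $\mathcal F^2$ is translation by a central element $\pm1\in G(k)$. So $\mathcal F^2$ acts trivially on invariant forms, and $D\circ\mathcal F=-D$.

By Proposition 5.4, write $D=B_1\circ\mathcal F-B_2$ with $B_1,B_2\in\mathcal N_0$. Put $\vartheta_0=\frac12(B_1+B_2)$. Then
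$$D=\tfrac12(D-D\circ\mathcal F)=\vartheta_0\circ\mathcal F-\vartheta_0 .$$
Hence $\Lambda=\vartheta+\vartheta_1+\vartheta_0$ is invariant under $\mathcal F$ and under $G(k)\times G(k)$. By Lemma 5.1 and the definition of $\mathcal N_0$, we have $\Lambda(f)=\vartheta(f)$ whenever $S(f)$ does not meet $X_\rho(k)\setminus G(k)$.

For a pure tensor $f$, the set $S(f)\cap X_\rho(k)$ is finite. Given $x\in X_\rho(k)$, choose a place $v$ and a compact open neighborhood $\Omega$ of $x$ in $X_\rho(k_v)$ containing no other point of this set. By Theorem A, $1_\Omega f\in\mathcal S$. Define
$$\mathrm{ev}_x(f)=\Lambda(1_\Omega f).$$
The form $\Lambda$ kills every pure tensor $f'$ for which $S(f')$ has no rational point. So $\mathrm{ev}_x(f)$ is independent of $v$ and $\Omega$, and it extends linearly to $\mathcal S$. For the same reason it depends only on the germs at $x$, and $\Lambda=\sum_x\mathrm{ev}_x$.

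For $x\in G(k)$ we get $\mathrm{ev}_x(f)=\vartheta(1_\Omega f)=f(x)$. The invariance properties of $\Lambda$ give the equivariance and the summation formula. This proves Theorem B. ∎
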